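\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}[1]{\smallskip\noindent{\sc Proof of #1}.}

\title[The effective diffusivity to all orders]{Diffusion in the curl of the Gaussian free field:\\ the effective diffusivity to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Brownian particle advected by the curl of the two-dimensional Gaussian free field with an ultra-violet cut-off, and the analogous critical drift in dimensions $d\ge3$. For every P\'eclet number $\epsilon$ we prove a complete asymptotic expansion of the annealed mean-squared displacement. In a fixed direction it begins with
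$\epsilon t\,(2\ln t+\frac{d-3}{d-1}\ln\ln t+C_\epsilon+o(1))^{1/2}$.
Previously only the leading term was known. We also expand to all orders the effective diffusivity in the presence of an infra-red cut-off. The proof shows that the renormalized perturbation series is asymptotic, by analytic continuation in the molecular diffusivity.
\end{abstract}

\maketitle

\section{Setting and statement of main results}\label{s:intro}

This paper determines the corrections to the law $t\sqrt{\ln t}$ for a passive tracer in a critical divergence-free Gaussian drift. Let $d\ge2$ and
\[
\Pi(k):=\mathrm{Id}-\frac{k\otimes k}{|k|^2},\qquad
\mu(\dif k):=\frac{d}{2(d-1)|\mathbb S^{d-1}|}\,|k|^{2-d}\,\dif k .
\]
The drift $b$ is the centered stationary Gaussian field on $\R^d$ with
\begin{equation}\label{cov}
\E\, b(x)\otimes b(0)=\int\mu(\dif k)\,\chi(|k|)\,e^{ik\cdot x}\,\Pi(k).
\end{equation}
The ultra-violet (UV) cut-off $\chi:[0,\infty)\to[0,1]$ is any measurable function with $1-\chi(r)=O(r)$ as $r\to0$ and $\chi(r)=O(r^{-p})$ as $r\to\infty$ for every $p$. We call $\chi(r)=I(r\le1)$ the \emph{sharp cut-off}. For $d=2$ it gives the model of Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW}, with the same normalization. The curl of a radially mollified Gaussian free field, as in \cite{ABK24}, is covered as well.

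Given a P\'eclet number $\epsilon>0$, the tracer solves
\[
\dif X_t=\epsilon b(X_t)\,\dif t+\sqrt2\,\dif W_t,\qquad X_0=0.
\]
The expectation $\E$ is taken over both $b$ and $W$. We fix a unit vector $\xi$, whose choice is immaterial by isotropy, and write $\gamma$ for Euler's constant.

\begin{theorem}\label{t:msd}
{\rm(i)} For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, as $t\to\infty$,
\begin{equation}\label{msd1}
\E(\xi\cdot X_t)^2=\epsilon t\,\Big(2\ln t+\frac{d-3}{d-1}\ln\ln t+C_\epsilon+O\Big(\frac{\ln\ln t}{\ln t}\Big)\Big)^{\frac12}.
\end{equation}
More precisely, let $w:=\big(\E(\xi\cdot X_t)^2/(2\epsilon t)\big)^2$. There are real numbers $\alpha_1',\alpha_2',\dots$ depending only on $d$, and a constant $c_\epsilon$ depending on $(d,\chi,\epsilon)$, such that for every $m\ge1$
\begin{equation}\label{msd2}
\ln(\epsilon t)=2w+\frac{3-d}{2(d-1)}\ln w+2c_\epsilon+1-\gamma+\sum_{j=1}^{m-1}\frac{\alpha_j'}{w^j}+O\big((\ln t)^{-m}\big).
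\end{equation}
{\rm(ii)} For the sharp cut-off, and uniformly in $0<\epsilon\le1$ and $t\ge1$,
\begin{equation}\label{msd3}
\Big(\frac{\E(\xi\cdot X_t)^2}{2t}\Big)^2=1+\frac{\epsilon^2}{2}\ln t+\frac{d-3}{4(d-1)}\,\epsilon^2\ln(1+\epsilon^2\ln t)+O(\epsilon^2).
\end{equation}
\end{theorem}

Solving \eqref{msd2} for $w$ continues \eqref{msd1} to any order in $1/\ln t$, with coefficients that are polynomials in $\ln\ln t$. To all orders, the cut-off and the P\'eclet number enter only through the prefactor $\epsilon$ and one additive constant. The $\ln\ln t$ correction is negative for $d=2$, absent for $d=3$, and positive for $d\ge4$.

As in \cite{CMOW}, we reach the mean-squared displacement through an infra-red (IR) cut-off. For $L\ge1$ let $X^{(L)}$ be the tracer obtained by inserting $I(|k|\ge L^{-1})$ into \eqref{cov}. It is diffusive \cite[Chapter 11]{KLO}, with effective diffusivity
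\[
\lambda_L:=\lim_{t\to\infty}\frac{\E(\xi\cdot X^{(L)}_t)^2}{2t}.
\]
We abbreviate $\beta:=\frac{1}{2(d-1)}$.

\begin{theorem}\label{t:lambda}
{\rm(i)} Let $u:=\lambda_L^2/\epsilon^2$. There are real numbers $\alpha_1,\alpha_2,\dots$ depending only on $d$ such that for every $\epsilon>0$ and $m\ge1$, as $L\to\infty$,
\begin{equation}\label{lam1}
\ln L=u+\beta\ln u+c_\epsilon+\sum_{j=1}^{m-1}\frac{\alpha_j}{u^j}+O\big((\ln L)^{-m}\big),
\end{equation}
with the same $c_\epsilon$ as in \eqref{msd2}. In particular $\lambda_L^2=\epsilon^2(\ln L-\beta\ln\ln L-c_\epsilon+o(1))$.

{\rm(ii)} For the sharp cut-off and every $\delta>0$ there is $C=C(d,\delta)$ such that for all $\epsilon>0$ and all $L\ge1$
\begin{equation}\label{lam2}
\big|\lambda_L^2-1-\epsilon^2\ln L+\beta\epsilon^2\ln(1+\epsilon^2\ln L)\big|\le C\,(\epsilon^4+\epsilon^{4+\delta}).
\end{equation}
\end{theorem}

Part (ii) also carries information for $\epsilon\gg1$, a regime left open in \cite{CMOW}: the ratio $\lambda_L^2/(\epsilon^2\ln L)$ is close to one as soon as $\ln L\gg\epsilon^{2+\delta}$. We do not claim that this threshold is optimal. All our results are annealed.

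After reviewing the literature in Section \ref{s:rel}, we explain the strategy in Section \ref{s:heur}. Section \ref{s:fock} estimates the bare perturbation series. Section \ref{s:power} contains the power counting, which is used in Section \ref{s:ren} to bound the renormalized series uniformly in the UV cut-off. The central step is Section \ref{s:cont}, where this series is shown to be asymptotic. Theorems \ref{t:lambda} and \ref{t:msd} are proved in Sections \ref{s:pf2} and \ref{s:pf1}.

\section{Related work}\label{s:rel}

The law $t\sqrt{\ln t}$ was predicted by renormalization group arguments \cite{FFQSS,BCGL}. Higher-loop computations for such models also exist in the physics literature, see \cite{HK}, and we make no claim of novelty for the formal value of $\beta$. The idea of trading time for an IR cut-off is due to Fannjiang \cite{F98}.

\smallskip

T\'oth and Valk\'o \cite{TV} proved super-diffusivity in $d=2$ with the Fock space method of \cite{LQSY}. Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT} obtained the predicted order up to powers of $\ln\ln t$, on the level of the Laplace transform. In \cite{CMOW}, the quantities $\E(\xi\cdot X_t)^2/2t$ and $\lambda_L$ were shown to be comparable to $(1+\frac{\epsilon^2}{2}\ln t)^{1/2}$ and $(1+\epsilon^2\ln L)^{1/2}$, with constants that are $1+O(\epsilon)$ for small $\epsilon$. Morfe, Otto and Wagner \cite{MOW} extended this approach to all $d\ge2$ and used it to exhibit intermittency.

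\smallskip

The sharpest earlier result that we know of is due to Armstrong, Bou-Rabee and Kuusi \cite[Theorem A]{ABK24}. For a class of not necessarily Gaussian drifts in $d\ge2$, they prove a quenched invariance principle. They also identify the leading term $\mathrm{const}\cdot\sqrt{\ln t}$ of $t^{-1}\E|X_t|^2$ for every $\epsilon$, with an error $O((\ln t)^{1/4+\delta})$. By Theorem \ref{t:msd}, for the drifts \eqref{cov} the true deviation has order $\ln\ln t/\sqrt{\ln t}$ when $d\neq3$, and it can be expanded with an error smaller than any power of $1/\ln t$. We do not recover their quenched statements. For recent work on neighboring models see \cite{ABK26,CKM}.

\smallskip

Our proof does not use quantitative homogenization, and several of its ingredients are classical. The Stieltjes representation of $\lambda_L$ is due to Avellaneda and Majda \cite{AM}. The splitting into diagonal and off-diagonal terms in Lemma \ref{l:graded} is that of \cite{LQSY,CHT}. Sections \ref{s:power} and \ref{s:ren} adapt Weinberg's power counting and the skeleton expansion of perturbative field theory \cite{W,R}. What we believe to be new is the use of these bounds, at orders almost as high as $\ln L$, as boundary data for the maximum principle in the complex molecular diffusivity. Extrapolating from a perturbative regime by means of a priori bounds is close in spirit to the polynomial method of \cite{CGTV}.

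\section{Heuristics: a two-loop ODE for $\lambda_L$}\label{s:heur}

This section is not used in the proofs. Let $\nu:=1/\epsilon$, $\tau:=\ln L$ and $u:=\lambda_L^2/\epsilon^2$. For the sharp cut-off, perturbation theory in $\nu^{-2}$ gives $u=\nu^2+\tau-(\beta\tau+O(1))\nu^{-2}+\cdots$, see Appendix \ref{a:loops}. Suppose that the modes below scale $L$ affect the next ones only through $\lambda_L$. Then $\dif u/\dif\tau$ is a function of $u$ alone, and necessarily
\begin{equation}\label{ode}
\frac{\dif u}{\dif\tau}=1-\frac{\beta}{u}+\cdots,
\end{equation}
which integrates to \eqref{lam1}. The obstacle is that the parameter of the expansion is $\tau/\nu^2$, which is large in the regime of interest. We get around it in three steps.
\begin{itemize}
\item {\sc Bare series}. For $\nu^2\gg\tau$, the terms of the expansion in $\nu^{-2}$ decrease geometrically up to order about $\tau$. Hence perturbation theory is accurate there up to an error of almost $e^{-\tau}$.
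\item {\sc Renormalized series}. After $\nu$ has been eliminated in favor of $u$, the $j$-th coefficient is at most $(Cj\ln(2+j))^j$, uniformly in $\tau$. Truncated at an order slightly below $\tau$, this series stays under control whenever $|u|\gtrsim\tau$, regardless of the size of $\nu$.
\item {\sc Continuation}. The difference between the true quantity and the truncated series is holomorphic and polynomially bounded in a sector of the $\nu$-plane. Seen from $\nu\sim1$, the region $|\nu|\gg\sqrt\tau$ has harmonic measure almost $\tau^{-1/2}$. Hence an error of almost $e^{-\tau}$ there leaves an error of almost $e^{-\sqrt\tau}$ at $\nu\sim1$.
\end{itemize}

\section{Estimate of the bare series}\label{s:fock}

We divide the generator by $\epsilon$ and rescale space so that the IR scale is one. From now on $K\ge1$, and $b$ has spectral measure $\chi(|k|/K)I(|k|\ge\kappa)\Pi(k)\mu(\dif k)$. Our object of study is
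\begin{equation}\label{Dformal}
D(\nu)=\nu+\E\big[(\xi\cdot b)\,(s-\nu\Delta-b\cdot\nabla)^{-1}(\xi\cdot b)\big],
\end{equation}
which is defined precisely in \eqref{Ddef}. The \emph{IR data} $(\kappa,s)$ are of one of two types:
\[
\text{type I: }\ \kappa=e^{-h}\text{ with }h\in[0,1],\ s=0;\qquad\qquad
\text{type II: }\ \kappa=0,\ s\neq0.
\]
The type I data $(1,0)$ are called the \emph{reference data}, and the corresponding objects carry a superscript $\circ$. We put $z:=s/\nu$. For type II we always assume $|\arg z|\le\pi-\vartheta$ for some fixed $\vartheta>0$. For type I, functions of $z$ are constants, and $|z|$ is to be read as $1$ in all bounds. The constants $C$, $c$, and those implicit in $\lesssim$, depend on $(d,\chi,\vartheta)$.

Let $\cH=\bigoplus_{n\ge1}\cH_n$ be the Wiener chaos decomposition of the centered, complex, square-integrable stationary fields generated by the drift with $\kappa=0$. Let $P:=-i\nabla$ and $\rho:=(a+|P|^2)^{1/2}$, where $a=0$ for type I and $a>0$ for type II. Unless stated otherwise, $a=|z|$ in the latter case. Define
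\[
S:=-\rho^{-1}(b\cdot\nabla)\rho^{-1},\qquad T:=\rho^{-2}(s+\nu|P|^2),\qquad
\varphi:=\rho^{-1}(\xi\cdot b)\in\cH_1 .
\]
Finally, let $\Xi:=1+\ln K+|\ln a|$, where the last term is omitted for type I.

\begin{lemma}\label{l:graded}
We have $\|\varphi\|^2\lesssim\Xi$ and $\|Sf\|^2\lesssim(\Xi+n)\|f\|^2$ for $f\in\cH_n$.
\end{lemma}

The point is that the bound is $\Xi+n$ and not $\Xi n$.

\pf{Lemma \ref{l:graded}} We identify $\cH_n$ with the symmetric kernels $f(k_1,\dots,k_n)$ with values in the complexification of $k_1^\perp\otimes\dots\otimes k_n^\perp$ that are square integrable for $\prod_l\chi(|k_l|/K)\mu(\dif k_l)$. Then $P=\sum_lk_l$. Since $b$ is divergence-free, $S=S_+-S_+^*$, where
\[
(S_+f)(k_0,\dots,k_n)=\frac{-i}{\sqrt{n+1}}\sum_{l=0}^nV\Big(\sum_{l'\ne l}k_{l'},k_l\Big)\otimes_l f\big((k_{l'})_{l'\neq l}\big),
\quad V(p,k):=\frac{I(|k|\ge\kappa)\Pi(k)p}{\rho(p)\rho(p+k)},
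\]
and $\otimes_l$ places the vector in the $l$-th slot. From $|\Pi(k)p|\le\min(|p|,|p+k|)$ and $\rho(k)\le\rho(p)+\rho(p+k)$ we get $|V(p,k)|\le2/\max(\rho(p),\rho(k))$. Hence both $\|\varphi\|^2$ and $\|f\|^{-2}$ times the diagonal part of $\|S_+f\|^2$ are bounded by
\[
4\int_{|k|\ge\kappa}\mu(\dif k)\frac{\chi(|k|/K)}{a+|k|^2}\lesssim\Xi .
\]

The off-diagonal part consists of $n(n+1)$ equal terms with weight $(n+1)^{-1}$. In such a term, freeze the $n-1$ variables shared by the two copies of $f$, and call their sum $Q$. It suffices to show that
\[
\mathcal K(k,k'):=\frac{|k|^{1-d/2}|k'|^{1-d/2}}{\max(|Q+k|,|k'|)\,\max(|Q+k'|,|k|)}
\]
is the kernel of an operator on $L^2(\R^d)$ that is bounded uniformly in $Q$. Let
\[
H(x,y):=(|x||y|)^{-d/2}\min(|x|/|y|,|y|/|x|).
\]
This kernel is bounded on $L^2(\R^d)$, by Schur's test with the weight $|x|^{-d/2}$. If $|k'|\le|k|$ and $x$ is the shorter of the vectors $k$ and $Q+k$, then
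\[
\mathcal K(k,k')\le|k'|^{1-d/2}\max(|x|,|k'|)^{-1-d/2}\le H(x,k').
\]
By symmetry, $\mathcal K(k,k')\le H(k,k')+H(Q+k,k')+H(k,Q+k')$, which proves the claim. \qed

\smallskip

By Lemma \ref{l:graded}, finite chaos expansions are analytic vectors of $S$. Hence $S$ is essentially skew-adjoint on them \cite[Theorem X.39]{RS}. Assume $\re\nu>0$ and, for type II, $\re s>0$. Then $T$ is bounded with strictly positive real part, and we may define
\begin{equation}\label{Ddef}
D(\nu):=\nu+\langle\varphi,(T+S)^{-1}\varphi\rangle .
\end{equation}
For type II this does not depend on $a$, because changing $a$ multiplies $\rho$ by a bounded invertible operator that preserves each $\cH_n$. Keeping $a$ fixed, we see that $D$ is holomorphic in $\nu$. We write
\[
\lambda(\nu,\tau):=D^\circ(\nu)\quad\text{for }K=e^\tau .
\]
By scaling, $D(\nu)=\lambda(\nu,\tau+h)$ for type I data. As recalled in Appendix \ref{a:prelim},
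\begin{gather}
\lambda_L=\epsilon\,\lambda(1/\epsilon,\ln L),\label{id1}\\
\int_0^\infty\dif t\,e^{-\sigma t}\,\tfrac12\E(\xi\cdot X_t)^2=\frac{\epsilon}{\sigma^2}D(1/\epsilon)\quad\text{for type II data with }s=\frac{\sigma K^2}{\epsilon},\label{id2}
\end{gather}
where $\re\sigma>0$ and $K\ge1$ is arbitrary.

\begin{lemma}\label{l:bare}
{\rm(i)} There are coefficients $D_n(z)$, holomorphic on $\mathbb C\setminus(-\infty,0]$ for type II, such that for all $n\ge1$ and $N\ge0$
\begin{gather}
|D_n(z)|\le\big(C(\Xi+n)\big)^n,\label{bare1}\\
\Big|D(\nu)-\nu-\sum_{n=1}^N\nu^{1-2n}D_n(z)\Big|\le\frac{|\nu|}{\varsigma}\Big(\frac{C(\Xi+N)}{|\nu|^2}\Big)^{N+1}.\label{bare2}
\end{gather}
Here $\varsigma:=\cos\arg\nu$ for type I and $\varsigma:=\min(\cos\arg\nu,\cos\arg s)$ for type II.

{\rm(ii)} For type II and $\nu>0$ we have $\nu|D(\nu)-\nu|\lesssim1+\ln K+|\ln(\re s/\nu)|$.

{\rm(iii)} The function $\lambda$ is continuous in $\tau$. For $0<\nu\le\nu'$ it satisfies
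\begin{equation}\label{st1}
\nu\le\lambda(\nu,\tau)\le\nu+\frac{C(1+\tau)}{\nu},\qquad
\frac{\nu}{\nu'}\le\frac{\lambda(\nu,\tau)}{\lambda(\nu',\tau)}\le\frac{\nu'}{\nu}.
\end{equation}
For $|\arg\nu|\le\theta<\frac\pi2$ it satisfies
\begin{equation}\label{st2}
|\arg\lambda(\nu,\tau)|\le\theta,\qquad|\lambda(\nu,\tau)|\ge(\cos\theta)\,\lambda(|\nu|,\tau).
\end{equation}
\end{lemma}

\pf{Lemma \ref{l:bare}} On finite chaos expansions,
\[
(T+S)^{-1}=\sum_{l=0}^{2N-1}(-T^{-1}S)^lT^{-1}+(T+S)^{-1}(ST^{-1})^{2N}.
\]
Terms with odd $l$ do not contribute to \eqref{Ddef}, since $S$ changes the chaos by one. Thus we set $\nu^{1-2n}D_n(z):=\langle\varphi,(T^{-1}S)^{2n-2}T^{-1}\varphi\rangle$. For $a=|z|$ we have $\|T^{-1}\|\lesssim|\nu|^{-1}$ and $\re T\ge\varsigma|\nu|$. The latter gives $\|(T+S)^{-1}\|\le(\varsigma|\nu|)^{-1}$, so that (i) follows from Lemma \ref{l:graded}. For (ii) take $a=\re s/\nu$, for which $\re T=\nu$.

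For the reference data $T=\nu$. Conjugation by the parity of the chaos turns $S$ into $-S$, so the spectral measure $\mathfrak m$ of $iS$ in the state $\varphi$ is even. Therefore
\[
\lambda(\nu,\tau)=\nu+\int\frac{\mathfrak m(\dif x)}{\nu+x^2/\nu},\qquad\mathfrak m(\R)=\|\varphi\|^2\lesssim1+\tau.
\]
For real $\nu$, this shows that $\lambda/\nu$ is non-increasing and $\nu\lambda$ is increasing, which gives \eqref{st1}. For $|\arg\nu|\le\theta$, the integrand lies in the same sector, and its modulus is at least its value at $|\nu|$. This gives \eqref{st2}. Finally, $\varphi$ and the restriction of $S$ to each $\cH_n$ are norm-continuous in $h$; for $S$, bound the off-diagonal terms of the difference by the diagonal ones. Continuity in $\tau$ then follows from strong resolvent convergence \cite[Theorem VIII.25]{RS}. \qed

\section{Power counting for connected diagrams}\label{s:power}

A \emph{diagram} $\pi$ of order $n$ is a partition of the vertices $\{1,\dots,2n\}$ into pairs $e=\{v<v'\}$, called \emph{chords}. The \emph{segment} $i\in\{1,\dots,2n-1\}$ joins the vertices $i$ and $i+1$. It is \emph{covered} by $e$ if $v\le i<v'$. The diagram is \emph{indecomposable} if every segment is covered. It is \emph{connected} if the graph on the chords, in which crossing chords are adjacent, is connected. Connected diagrams are indecomposable.

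Given $r\ge0$ and a momentum $k_e\in\R^d$ for each chord, the segments carry the momenta
\[
q_i:=r\xi+\sum_{e\text{ covers }i}k_e .
\]
Let $p_1=p_{2n}:=\xi$, and $p_v:=q_v$ for all other $v$. For indecomposable $\pi$ and a function $\Lambda$ on $[0,\infty)$ define
\begin{equation}\label{Ipi}
I_\pi[\Lambda](r):=(-1)^{n-1}\int\prod_{e=\{v,v'\}}\Big(\mu(\dif k_e)\,\chi\big(\tfrac{|k_e|}K\big)I(|k_e|\ge\kappa)\;p_v\cdot\Pi(k_e)p_{v'}\Big)\prod_{i=1}^{2n-1}G(q_i),
\end{equation}
where $G(q):=(s+\Lambda(|q|)|q|^2)^{-1}$. By isotropy this does not depend on $\xi$. Wick's theorem yields
\begin{equation}\label{wick}
\nu^{1-2n}D_n(s/\nu)=\sum_{\pi\text{ indecomposable of order }n}I_\pi[\nu](0).
\end{equation}
Decomposable diagrams do not appear, since an uncovered segment corresponds to a passage through the constants, which are orthogonal to $\cH$. The integrals converge absolutely by \eqref{major} below.

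Chords and segments are both called \emph{edges}, and $y_j$ denotes the momentum of the edge $j$. With $\jb y:=1+|y|$ we put
\[
y_+:=\max_j\jb{y_j},\qquad y_-:=\min_j\jb{y_j},\qquad
W:=\prod_{v=1}^{2n}\Big(\max_{j\text{ incident to }v}\jb{y_j}\Big)^{-1}.
\]
Note that $W\le\prod_e\jb{k_e}^{-2}$. Also $\jb r\le2y_+$, because $r\xi$ is the difference of the two momenta at the first vertex. Let $\omega(k):=\min(1,K/|k|)$, so that $\chi(|k|/K)\lesssim\omega(k)$. The next lemma says that all momenta in a connected diagram tend to have the same size.

\begin{lemma}\label{l:power}
Let $\pi$ be connected of order $n$ and let $\Theta\ge2+n+\ln K$. For every $r\ge0$ and every segment $i$,
\[
\int\prod_e\omega(k_e)\mu(\dif k_e)\;W\,\frac{y_+}{y_-}\,\frac{\jb{q_i}}{|q_i|}\le\Theta^{Cn}.
\]
\end{lemma}

\pf{Lemma \ref{l:power}} We split the domain into cells, on which each edge has a fixed level $l_j\in\mathbb N_0$, defined by $2^{l_j}\le\jb{y_j}<2^{l_j+1}$. Each $y_j$ is an affine function of $(k_e)$, and its linear part is described by a vector in $\{0,1\}^n$. Fix a cell. For a threshold $l\in\mathbb N_0$, call $j$ \emph{soft} if $l_j\le l$ and \emph{hard} otherwise. Let
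\begin{itemize}
\item $c(l)$ be the number of soft chords,
\item $\operatorname{rk}(l)\ge c(l)$ be the rank of the linear parts of the soft edges,
\item $x(l)$ be the number of vertices incident to a soft chord and to a hard segment.
\end{itemize}

Go through the edges by increasing level. At level $0$ take the chords first, followed by $i$ if $l_i=0$. Keep an edge if its linear part is independent of those already kept. This produces a set $J$ of $n$ edges, of which $n-\operatorname{rk}(l)$ are hard at threshold $l$. We use $(y_j)_{j\in J}$ as variables of integration. The Jacobian is a non-zero integer, hence at least one in modulus. Therefore
\begin{equation}\label{vol}
\int_{\rm cell}\prod_e\mu(\dif k_e)\frac{\jb{q_i}}{|q_i|}\le C^n\prod_e2^{(2-d)l_e}\prod_{j\in J}2^{dl_j}
=C^n\prod_{l\ge0}2^{(2-d)(n-c(l))+d(n-\operatorname{rk}(l))}.
\end{equation}
The singularities at level $0$ are harmless in \eqref{vol}. Indeed, all chords of level $0$ belong to $J$. If $l_i=0$, then either $i\in J$, or $i$ is covered only by chords of level $0$. In the latter case we use $\sup_y\int_{|k|<1}\dif k\,|k|^{2-d}|k+y|^{-1}<\infty$ for one of these chords.

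At threshold $l$, exactly $2(n-c(l))+x(l)$ vertices are incident to a hard edge. Hence $W\le\prod_l2^{-2(n-c(l))-x(l)}$ on the cell, and
\begin{equation}\label{cell}
\int_{\rm cell}\prod_e\mu(\dif k_e)\,W\frac{\jb{q_i}}{|q_i|}\le C^n\prod_{l\ge0}2^{-d(\operatorname{rk}(l)-c(l))-x(l)}.
\end{equation}
We claim that the $l$-th factor is at most $\frac12$ whenever there are both soft and hard edges. Otherwise $\operatorname{rk}(l)=c(l)$ and $x(l)=0$. The first identity forces every segment covered by a hard chord to be hard. The second one then prevents a soft chord from crossing a hard one. By connectedness, the chords are either all hard or all soft. In the first case all segments are hard, since they are covered. In the second case all segments are soft, since $x(l)=0$. This proves the claim, and so the product in \eqref{cell} is at most $2y_-/y_+$.

It remains to sum over the cells. Let $X:=\sum_e(l_e-\log_2K)_+$, so that $\prod_e\omega(k_e)\le C^n2^{-X}$. Given the levels of the chords, we have $|q_{i'}-r\xi|\le nK2^{X+1}$ for every segment $i'$, which leaves at most $C(\Theta+X)$ choices for its level. Since $n\le\Theta$,
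\[
\sum_{(l_e)}2^{-X}\big(C(\Theta+X)\big)^{2n}\le(C\Theta)^{2n}\sum_{(l_e)}2^{-X/2}\le(C\Theta)^{3n}.
\]
\qed

\smallskip

For locally Lipschitz $f:[0,\infty)\to\mathbb C$ let $[f](r):=|f(r)|+\jb r|f'(r)|$. For $r_0\ge0$ define
\[
\|f\|:=\operatorname*{ess\,sup}_r\,[f](r),\qquad
\|f\|_{r_0}:=\operatorname*{ess\,sup}_r\frac{[f](r)}{1+\jb r/\jb{r_0}},\qquad
\|f\|_*:=\sup_r\,\jb r|f(r)|.
\]
In the rest of this section and in the next, $\nu$ is close to $1$ and we take $s=z$. Fix $\eta=\eta(\vartheta)>0$ so small that $|s+\Lambda x|\gtrsim|s|+x$ for all $x\ge0$ and $|\Lambda-1|\le3\eta$. Let $\mathcal B:=\{\Lambda:\|\Lambda-1\|\le2\eta\}$.

\begin{lemma}\label{l:I}
Let $\pi$ be connected of order $n$ and let $\Theta\ge2+n+\ln K+|z|+|z|^{-1}$. Then $I_\pi$ is holomorphic on $\mathcal B$. For $\Lambda,\Lambda+f\in\mathcal B$ and $\delta I:=I_\pi[\Lambda+f]-I_\pi[\Lambda]$,
\begin{gather}
\|I_\pi[\Lambda]\|\le\Theta^{Cn},\qquad\|\delta I\|\le\Theta^{Cn}\|f\|,\qquad\|\delta I\|_*\le\Theta^{Cn}\|f\|_*,\label{I1}\\
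|\partial_r\delta I|\le\Theta^{Cn}\|f\|_{r_0}\big(\jb r^{-1}+\jb{r_0}^{-1}\big).\label{I2}
\end{gather}
Let $\tilde I_\pi$ be defined with the same IR data and with $(\tilde\chi,\tilde K)$ in place of $(\chi,K)$, where $1\le\tilde K\le K\le e\tilde K$. Then, with $C$ depending also on $\tilde\chi$,
\begin{equation}\label{I3}
\big|\partial_r(I_\pi[\Lambda]-\tilde I_\pi[\Lambda])\big|\le\Theta^{Cn}\tilde K^{-1},\qquad
\|I_\pi[\Lambda]-I^\circ_\pi[\Lambda]\|_*\le\Theta^{Cn}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{l:I}} Let $F$ denote the integrand in \eqref{Ipi} without the factors $\mu(\dif k_e)\chi(|k_e|/K)$. We claim that
\begin{equation}\label{major}
|F|\le\Theta^{Cn}W,\qquad|\partial_rF|\le\Theta^{Cn}W\sum_i|q_i|^{-1}.
\end{equation}
Assign a factor $|G(q_i)|^{1/2}$ to each end of the segment $i$. This factor is $\lesssim|q_i|^{-1}$, and for type II it is also $\lesssim\Theta^{1/2}\jb{q_i}^{-1}$. At an inner vertex $v$ with chord $e$ we have $q_v-q_{v-1}=\pm k_e$. Hence
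\[
|\Pi(k_e)p_v|\le\min(|q_{v-1}|,|q_v|),\qquad|k_e|\le2\max(|q_{v-1}|,|q_v|).
\]
At the first vertex, $|\Pi(k_e)\xi|=|\xi\wedge q_1|/|k_e|\le\min(1,|q_1|/|k_e|)$, and likewise at the last one. Recalling that $|k_e|\ge e^{-1}$ for type I, we see that each vertex contributes at most $C\Theta$ times its factor in $W$. This is the first bound in \eqref{major}; it holds for all indecomposable diagrams. The second one follows from $|\partial_rG(q_i)|\lesssim|G(q_i)|/|q_i|$ and from $|\partial_r\Pi(k_e)p_v|\le1$ at inner vertices. For almost every $(k_e)$ no $q_i$ vanishes for any $r$, so $F$ is locally Lipschitz in $r$. By Fubini's theorem, it is then enough to bound the integral of $|\partial_rF|$.

Differentiating $F$ with respect to $\Lambda$ in the direction $f$ produces a sum over the segments $i$, with the extra factor $-f(|q_i|)|q_i|^2G(q_i)$. This factor is $\lesssim|f(|q_i|)|$, and its $r$-derivative is $\lesssim[f](|q_i|)/|q_i|$. Thus the change $\delta F$ of $F$ satisfies
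\[
|\delta F|\le\Theta^{Cn}W\sum_{i'}|f(|q_{i'}|)|,\qquad
|\partial_r\delta F|\le\Theta^{Cn}W\sum_{i'}[f](|q_{i'}|)\sum_i|q_i|^{-1}.
\]
Expanding each $G$ in a geometric series in $f$ gives holomorphy in the same way. Now \eqref{I1} and \eqref{I2} follow from Lemma \ref{l:power} and the inequalities
\[
\frac1{|q_i|}\le\frac{\jb{q_i}}{|q_i|}\frac1{y_-},\qquad
\frac1{y_-}\le\frac{y_+}{y_-}\frac2{\jb r},\qquad
\frac1{y_-}\Big(1+\frac{y_+}{\jb{r_0}}\Big)\le\frac{y_+}{y_-}\Big(\frac2{\jb r}+\frac1{\jb{r_0}}\Big).
\]

For the first part of \eqref{I3}, note that $|\chi(|k|/K)-\tilde\chi(|k|/\tilde K)|\lesssim\omega(k)\jb k/\tilde K$. Hence the two products of cut-off functions differ by at most $C^ny_+\tilde K^{-1}\prod_e\omega(k_e)$, and Lemma \ref{l:power} applies. For the second part it suffices to show $|F-F^\circ|\le\Theta^{Cn}W/y_-$. If $y_-\le2$, this follows from \eqref{major}. If $y_->2$, all indicator functions are equal to one, and $|G(q_i)-G^\circ(q_i)|\lesssim|s||q_i|^{-2}|G^\circ(q_i)|$. \qed

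\section{Estimate of the renormalized series}\label{s:ren}

We introduce a bookkeeping parameter $g$ and the formal series
\[
D(\nu;g):=\nu+\sum_{n\ge1}g^n\nu^{1-2n}D_n(s/\nu).
\]
The \emph{renormalized coefficients} $B_{K,j}$ are defined by the identity of formal power series
\begin{equation}\label{Bdef}
D(\nu;g)=\sum_{j\ge0}g^j\,B_{K,j}\Big(\frac{s}{D^\circ(\nu;g)}\Big)D^\circ(\nu;g)^{1-2j}.
\end{equation}
On both sides, the coefficient of $g^n$ is $\nu^{1-2n}$ times a function of $s/\nu$. Hence \eqref{Bdef} determines the $B_{K,j}$ recursively, starting with $B_{K,0}=1$. For type II they are holomorphic on $\mathbb C\setminus(-\infty,0]$, and for type I they are real numbers depending on $h$. Equivalently, if $s=z$ and $\nu(g)=1+O(g)$ solves $D^\circ(\nu(g);g)=1$, then $B_{K,j}(z)$ is the $j$-th coefficient of $D(\nu(g);g)$. Only terms of order at most $j$ matter for this.

\begin{proposition}\label{p:ren}
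For $j\ge1$ the limit $B_j:=\lim_{K\to\infty}B_{K,j}$ exists and does not depend on $\chi$. With $\ell:=\ln(2+j)+|\ln|z||$, we have for all $K\ge1$
\begin{align}
|B_{K,j}(z)-B_j(z)|&\le K^{-1/4}e^{Cj\ell},\label{B1}\\
|B_{K,j}(z)|&\le(Cj\ell)^j.\label{B2}
\end{align}
\end{proposition}

\pf{Proposition \ref{p:ren}} We start by resumming the diagrams. In an indecomposable diagram, consider the connected component of the chord at the first vertex. Any other chord has both ends in the same gap of this component, so the component contains the last vertex. Thus every indecomposable diagram arises in exactly one way from a connected one, by inserting a (possibly empty) string of indecomposable diagrams into each segment. Summing over the strings is a geometric series. It follows that the formal series $\Lambda:=\nu+\sum_{\pi\text{ indec.}}g^{n(\pi)}I_\pi[\nu]$ solves
\begin{equation}\label{DS}
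\Lambda=\nu+\sum_{\pi\text{ connected}}g^{n(\pi)}I_\pi[\Lambda].
\end{equation}
This equation determines $\Lambda$ order by order, and $\Lambda(0)=D(\nu;g)$ by \eqref{wick}.

Fix $j$ and let $\Theta:=2+j+\ln K+|z|+|z|^{-1}$. Let $\mathcal I$ be the sum in \eqref{DS}, restricted to $n(\pi)\le j$. There are at most $(2n)^n$ diagrams of order $n$. Hence for $|g|\le\Theta^{-C}$, the map $\mathcal I$ satisfies \eqref{I1}--\eqref{I3} with $\Theta^{Cn}$ replaced by $\eta_1:=c/\Theta$, where $c$ is as small as we please. For $|\nu-1|\le\eta$, the map $\Lambda\mapsto\nu+\mathcal I[\Lambda]$ is then a contraction of $\mathcal B$. From now on $\Lambda$ denotes its fixed point. It is holomorphic in $(\nu,g)$, and it agrees with the formal series up to order $j$.

\smallskip

We next establish two stability estimates. The first concerns the IR data. Let $\Lambda$ and $\Lambda^\circ$ have the same $(\chi,K,\nu,g)$. By \eqref{I1} and \eqref{I3}, the distance of their Picard iterates, started at $\nu$, stays below $1$ in $\|\cdot\|_*$. Hence
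\begin{equation}\label{IR}
|\Lambda(r)-\Lambda^\circ(r)|\le\jb r^{-1}.
\end{equation}
The second concerns the UV data. Let $\Lambda$ and $\tilde\Lambda$ have the same IR data and the same $g$, and belong to $(\chi,K,\nu)$ and $(\tilde\chi,\tilde K,\tilde\nu)$, where $\tilde K\le K\le e\tilde K$. Put $f:=\Lambda-\tilde\Lambda$. The constants $\nu$ and $\tilde\nu$ disappear upon differentiation, so \eqref{I2} and \eqref{I3} give
\[
|f'(r)|\le\eta_1\|f\|_{r_0}\big(\jb r^{-1}+\jb{r_0}^{-1}\big)+\eta_1\tilde K^{-1}.
\]
Let $r_0\le K$. We integrate from $r_0$ and use $|\ln(\jb r/\jb{r_0})|\le\Theta+\jb r/\jb{r_0}$, to obtain
\[
\|f\|_{r_0}\le|f(r_0)|+C\eta_1\Theta\|f\|_{r_0}+C\jb{r_0}/\tilde K.
\]
Since $\|f\|_{r_0}\le\|f\|<\infty$, the middle term can be absorbed:
\begin{equation}\label{UV}
\|f\|_{r_0}\lesssim|f(r_0)|+\jb{r_0}/\tilde K.
\end{equation}

\smallskip

We now combine the two. By Rouch\'e's theorem there are holomorphic functions $\nu(g)$ and $\tilde\nu(g)$, with values within $\eta$ of $1$, for which $\Lambda^\circ(0)=\tilde\Lambda^\circ(0)=1$. We use these values for the given IR data, too. Let $r_1:=\tilde K^{1/2}$. Estimate \eqref{UV} for the reference data, with $r_0=0$, gives $|\Lambda^\circ(r_1)-\tilde\Lambda^\circ(r_1)|\lesssim\tilde K^{-1/2}$. By \eqref{IR} the same bound holds for $|\Lambda(r_1)-\tilde\Lambda(r_1)|$. Then \eqref{UV} with $r_0=r_1$ yields
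\[
|\Lambda(0)-\tilde\Lambda(0)|\lesssim\tilde K^{-1/2}\quad\text{for }|g|\le\Theta^{-C}.
\]
The $j$-th Taylor coefficient of this difference is $B_{K,j}-\tilde B_{\tilde K,j}$. By Cauchy's estimate and $\Theta\lesssim e^\ell(1+\ln\tilde K)$,
\[
|B_{K,j}(z)-\tilde B_{\tilde K,j}(z)|\le\tilde K^{-1/2}\Theta^{Cj}\le\tilde K^{-1/4}e^{Cj\ell}.
\]
Taking $\tilde\chi=\chi$ and summing over a geometric sequence of cut-offs gives the existence of $B_j$ and \eqref{B1}. Taking $\tilde K=K$ shows that $B_j$ does not depend on $\chi$.

\smallskip

We finally turn to \eqref{B2}. Truncate $D(\nu;g)$ and $D^\circ(\nu;g)$ at order $j$. By \eqref{bare1}, both truncations differ from $\nu$ by at most $\eta/2$ if $|\nu-1|\le\eta$ and $|g|\le c/(\Xi+j)$. The theorems of Rouch\'e and Cauchy, used as before, give $|B_{K,j}|\le(C(\Xi+j))^j$. This proves \eqref{B2} for $K\le K_0:=e^{4Cj\ell}$, with $C$ from \eqref{B1}. For $K\ge K_0$, \eqref{B1} gives $|B_{K,j}-B_{K_0,j}|\le2$. \qed

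\smallskip

The first coefficients are computed in Appendix \ref{a:loops}:
\begin{equation}\label{coef}
\text{type I: }\ B_1=\frac h2,\quad B_2=-\frac{h^2}8-\frac{\beta h}2;\qquad\qquad
\text{type II: }\ B_1(z)=-\frac14\ln z .
\end{equation}
For the sharp cut-off and type I, $B_{K,1}=h/2$ holds for every $K$.

\section{Analytic continuation in the molecular diffusivity}\label{s:cont}

Fix $\delta\in(0,\frac14)$. We call a pair $(\nu,\tau)$ of positive numbers \emph{admissible} if
\[
\nu\ge\tau^{\delta-\frac12}\qquad\text{and}\qquad\lambda(\nu',\tau)^2\ge\tau/8\quad\text{for all }\nu'\ge\nu .
\]
From now on, constants may depend also on $\delta$ and on the order $m$.

\begin{proposition}\label{p:main}
Let $m\ge1$, and let $(\nu,\tau)$ be admissible with $\tau\ge\tau_*(d,\chi,\delta,m)$. Put $K=e^\tau$ and $\lambda=\lambda(\nu,\tau)$. Consider IR data of type I, or of type II with $s=\lambda\zeta$, $\re\zeta=1$ and $|\zeta|\le\tau^{m+1}$. Then
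\begin{equation}\label{main}
\Big|D(\nu)-\sum_{j=0}^{m-1}B_{K,j}(\zeta)\lambda^{1-2j}\Big|\lesssim(1+\ln|\zeta|)^m\,\lambda^{1-2m},
\end{equation}
where $|\zeta|$ is read as $1$ for type I.
\end{proposition}

\pf{Proposition \ref{p:main}} We keep $s$ and $\tau$ fixed and drop $\tau$ from the notation. Set
\[
N:=\lfloor\tau^{1-\delta/3}\rfloor,\qquad\alpha:=\frac{1-2\delta/3}{1-\delta}>1,\qquad\theta:=\frac{\pi}{2\alpha}<\frac\pi2,\qquad R:=C_1\sqrt\tau,
\]
where $C_1$ is a large constant. We use the preceding sections with $\vartheta=\frac12(\frac\pi2-\theta)$. If $\nu\ge R$ let $U:=\{\nu\}$. Otherwise let $U$ be the truncated sector
\[
U:=\big\{\tfrac\nu2+\upsilon\;:\;|\arg\upsilon|\le\theta,\ |\upsilon|\le2R\big\}.
\]
By admissibility, \eqref{st1} and \eqref{st2}, every $\nu'\in U$ satisfies
\begin{equation}\label{onU}
|\arg\nu'|\le\theta,\qquad|\arg\lambda(\nu')|\le\theta,\qquad|\lambda(\nu')|\gtrsim\sqrt\tau .
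\end{equation}
Moreover, for type II the ratios $|s/\nu'|$ and $|s/\lambda(\nu')|$ lie between $\tau^{-C}$ and $\tau^C$; here we use \eqref{bare2} with $N=0$ to bound $\lambda(\nu')$ from above. Hence $\Xi+N\le3\tau$ and $\varsigma\ge\tau^{-C}$ in Lemma \ref{l:bare}, and $\ell\lesssim\ln\tau$ for $j\le N$ in Proposition \ref{p:ren}. Define
\[
\mathsf B(\lambda';g):=\sum_{j=0}^Ng^jB_{K,j}(s/\lambda')\lambda'^{\,1-2j},\qquad
E(\nu'):=D(\nu')-\mathsf B(\lambda(\nu');1).
\]
Since $N\ln\tau=o(\tau)$, estimate \eqref{B2} shows that the $j$-th term of $\mathsf B$ is at most $2^{-j}|\lambda'|$ at all points where we use it. Indeed, these points will satisfy $|g|\lesssim|\lambda'|^2/\tau$.

\smallskip

We first estimate $E$ at points $\nu'\in U$ with $|\nu'|\ge R$. Let $g_0:=e|\nu'|^2/R^2\ge e$. Choose $\eta'\in(0,\frac16)$, depending only on $\theta$, such that the disc $|\lambda'-\nu'|\le3\eta'|\nu'|$ lies in the sector $|\arg\lambda'|\le\theta+\vartheta$. On this disc, $|\mathsf B(\lambda';g)|\lesssim|\nu'|$ for $|g|\le g_0$. By Cauchy's estimate, $\mathsf B(\cdot\,;1)$ has a bounded Lipschitz constant on the concentric disc of radius $2\eta'|\nu'|$.

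Let $D_{\le N}(g)$ and $D^\circ_{\le N}(g)$ be the truncations of $D(\nu';g)$ and $D^\circ(\nu';g)$ at order $N$. By \eqref{bare1}, both are within $\eta'|\nu'|$ of $\nu'$ for $|g|\le g_0$, provided $C_1$ is large. Therefore
\[
g\mapsto D_{\le N}(g)-\mathsf B\big(D^\circ_{\le N}(g);g\big)
\]
is holomorphic and $O(|\nu'|)$ on $|g|\le g_0$. By \eqref{Bdef} it is $O(g^{N+1})$ at the origin. By Schwarz's lemma, its value at $g=1$ is $O(|\nu'|g_0^{-N-1})$. On the other hand, \eqref{bare2} gives
\[
|D(\nu')-D_{\le N}(1)|+|\lambda(\nu')-D^\circ_{\le N}(1)|\le\tau^C|\nu'|g_0^{-N-1}.
\]
With the Lipschitz bound, we conclude that
\begin{equation}\label{Elarge}
|E(\nu')|\le\tau^C|\nu'|g_0^{-N-1}\qquad\text{for }\nu'\in U,\ |\nu'|\ge R.
\end{equation}

\smallskip

We now claim that
\begin{equation}\label{Esmall}
|E(\nu)|\lesssim\lambda^{1-2m}.
\end{equation}
If $\nu\ge R$, this follows from \eqref{Elarge}, because $g_0^{-N-1}\le e^{m-N}g_0^{-m}$ and $\lambda\lesssim\nu$. Now let $\nu<R$. By \eqref{onU}, the function $E$ is holomorphic on $U$. By the bound on $\mathsf B$ and by \eqref{bare2} with $N=0$, it satisfies $|E|\le\tau^C$ there. Consider
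\[
\upsilon\mapsto E(\tfrac\nu2+\upsilon)\exp\big(N(\upsilon/2R)^\alpha\big).
\]
On the rays $\arg\upsilon=\pm\theta$ the exponential has modulus one. On the arc $|\upsilon|=2R$ it has modulus at most $e^N$, while $|E|\le\tau^Ce^{-N}$ by \eqref{Elarge}. By the maximum principle the product is bounded by $\tau^C$. Evaluating it at $\upsilon=\nu/2$ and using $\nu/R\gtrsim\tau^{\delta-1}$, we find
\[
|E(\nu)|\le\tau^C\exp\big(-N(\nu/4R)^\alpha\big)\le\tau^C\exp(-c\tau^{\delta/3}).
\]
Since $\lambda\lesssim\tau^{3/2}$ by \eqref{st1}, this proves \eqref{Esmall}.

\smallskip

It remains to discard the terms $m\le j\le N$ of $\mathsf B(\lambda;1)$. Let $\ell_j:=\ln(2+j)+\ln|\zeta|$. Since $Cj\ell_j\le\lambda^2/2$, estimate \eqref{B2} bounds the sum of these terms by
\[
\lambda^{1-2m}\sum_{j\ge m}(Cj\ell_j)^m2^{m-j}\lesssim(1+\ln|\zeta|)^m\lambda^{1-2m}.
\]
\qed

\section{Proof of Theorem \ref{t:lambda}}\label{s:pf2}

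Write $u(\nu,\tau):=\lambda(\nu,\tau)^2$. We square \eqref{main} for type I with $m=3$, and insert \eqref{B1} and \eqref{coef}. For admissible $(\nu,\tau)$ with $\tau$ large and for $h\in[0,1]$, this gives the rigorous version of \eqref{ode}:
\begin{equation}\label{step}
u(\nu,\tau+h)=u+h-\frac{\beta h}{u}+O\big(u^{-2}+e^{-\tau/4}\big),\qquad u=u(\nu,\tau).
\end{equation}
For the sharp cut-off, $e^{-\tau/4}$ may be replaced by $e^{-\tau/4}u^{-1}$. Fix $\tau_0\ge4$ so large that \eqref{step} holds for $\tau\ge\tau_0$ and implies
\begin{equation}\label{crude}
|u(\nu,\tau+h)-u(\nu,\tau)-h|\le\tfrac14 .
\end{equation}
Admissibility is now obtained by a bootstrap, in which $\nu$ is halved at each stage.

\begin{lemma}\label{l:boot}
Let $M:=2^{2/(1-2\delta)}>4$, $\nu_i:=2^{-i}\sqrt{\tau_0}$ and $\tau_i:=M^i\tau_0$. There is a constant $A$ such that for all $i\ge0$ and $\tau\ge\tau_i$
\begin{equation}\label{boot}
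u(\nu,\tau)\ge\tau/2\quad\text{for all }\nu\ge\nu_i,\qquad\qquad u(\nu_i,\tau)\le A\tau .
\end{equation}
In particular $(\nu,\tau)$ is admissible if $\nu\ge\nu_i$ and $\tau\ge\tau_i$.
\end{lemma}

\pf{Lemma \ref{l:boot}} The choice of $M$ ensures $\nu_{i+1}\ge\tau_i^{\delta-1/2}$ for all $i$. For $\nu\ge\nu_0$ we have $u(\nu,\tau_0)\ge\tau_0$ by \eqref{st1}. By induction on $n$ and \eqref{crude}, the pair $(\nu,\tau_0+n)$ is admissible for all $\nu\ge\nu_0$, and
\[
u(\nu,\tau_0+n+h)\ge\tau_0+\tfrac34n+h-\tfrac14 .
\]
This is the lower bound for $i=0$. The upper bound follows from \eqref{st1} and \eqref{crude}, with a constant $A$ that we choose so large that $4A/M+\frac54\le A$.

Assume \eqref{boot} for $i$. By \eqref{st1} we have $u(\nu,\tau)\ge\tau/8$ for $\nu\ge\nu_{i+1}$ and $\tau\ge\tau_i$, and also $u(\nu_{i+1},\tau_i)\le4A\tau_i$. Hence all these pairs are admissible, and \eqref{crude} yields
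\[
|u(\nu,\tau)-u(\nu,\tau_i)-(\tau-\tau_i)|\le\tfrac14(\tau-\tau_i+1).
\]
For $\tau\ge M\tau_i$ we obtain $u(\nu,\tau)\ge\frac9{16}\tau$ and $u(\nu_{i+1},\tau)\le(4A/M+\frac54)\tau\le A\tau$. \qed

\pf{Theorem \ref{t:lambda}} We start with (i). Fix $\nu=1/\epsilon$ and write $u(\tau)=u(\nu,\tau)$, which equals $\lambda_L^2/\epsilon^2$ by \eqref{id1}. For large $\tau$ the pair $(\nu,\tau)$ is admissible and $u(\tau)$ is comparable to $\tau$, by Lemma \ref{l:boot} and \eqref{crude}. With the type I coefficients for $h=1$, form the formal series
\[
\mathsf F(u):=u\Big(\sum_{j\ge0}B_ju^{-j}\Big)^2=u+1-\frac\beta u+\cdots,
\]
which depends only on $d$. By Proposition \ref{p:main} and \eqref{B1}, $u(\tau+1)$ has the asymptotic expansion $\mathsf F(u(\tau))$ to all orders.

We solve Abel's equation for $\mathsf F$. The function $\Phi_1(u):=u+\beta\ln u$ satisfies $\Phi_1(\mathsf F(u))-\Phi_1(u)=1+O(u^{-2})$, and $\mathsf F(u)^{-j}-u^{-j}=-ju^{-j-1}+O(u^{-j-2})$. Hence there is a unique sequence $(\alpha_j)$ such that for all $m$
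\[
\Phi_m(u):=u+\beta\ln u+\sum_{j=1}^{m-1}\alpha_ju^{-j}\quad\text{satisfies}\quad\Phi_m(\mathsf F(u))-\Phi_m(u)=1+O(u^{-m-1}).
\]
Thus $\tau-\Phi_m(u(\tau))$ changes by $O(\tau^{-m-1})$ when $\tau$ increases by one. It therefore converges along $\tau+\mathbb N$, and it differs from its limit by $O(\tau^{-m})$. By \eqref{step} its oscillation on $[\tau,\tau+1]$ tends to zero, so the limit is a constant $c_\epsilon$. This constant does not depend on $m$, and \eqref{lam1} follows.

\smallskip

We turn to (ii). After division by $\epsilon^2$, and up to renaming $\delta$, the claim reads
\begin{equation}\label{goal}
\big|u(\nu,\tau)-\nu^2-\tau+\beta\ln(1+\tau/\nu^2)\big|\lesssim\nu^{-2}+\nu^{-2/(1-2\delta)}.
\end{equation}
For admissible pairs with $\tau\ge\tau_0$, estimate \eqref{step} for the sharp cut-off gives
\begin{equation}\label{step2}
\Phi_1(u(\nu,\tau+h))-\Phi_1(u(\nu,\tau))-h=O\big(u^{-2}+e^{-\tau/4}u^{-1}\big).
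\end{equation}

Let first $\nu\ge\nu_0$. For $\tau\le\tau_0$, \eqref{bare2} with $N=1$ and $D_1^\circ=\tau/2$ gives $u=\nu^2+\tau+O(\nu^{-2})$. For $\tau\ge\tau_0$ we have $u\ge\max(\nu^2,\tau/2)$, so the errors in \eqref{step2} sum to $O(\nu^{-2})$. Hence for all $\tau\ge0$
\[
u=\nu^2+\tau-\beta\ln(u/\nu^2)+O(\nu^{-2}).
\]
Since $u\ge\nu^2$, this implies $|u-\nu^2-\tau|\lesssim1+\ln(1+\tau/\nu^2)\le(\nu^2+\tau)/\nu^2$. As $u\gtrsim\nu^2+\tau$, we get $\ln(u/\nu^2)=\ln(1+\tau/\nu^2)+O(\nu^{-2})$, which proves \eqref{goal}.

Let now $\nu_j\le\nu<\nu_{j-1}$ for some $j\ge1$. Then $\nu^{-2}\lesssim\tau_j\lesssim\nu^{-2/(1-2\delta)}$. For $\tau\le\tau_0$, \eqref{st1} gives $u\lesssim\nu^{-2}$. For $\tau_i\le\tau\le\tau_{i+1}$ with $i<j$, \eqref{st1} and \eqref{boot} give $u(\nu,\tau)\le4^{j-i}A\tau_{i+1}\lesssim\tau_j$. So for $\tau\le\tau_j$, every term on the left of \eqref{goal} is $O(\tau_j)$. For $\tau\ge\tau_j$, summing \eqref{step2} from $\tau_j$ yields $u+\beta\ln u=\tau+O(\tau_j)$. Here $u$ is comparable to $\tau$, so $\ln u=\ln(1+\tau/\nu^2)+O(\tau_j)$. This proves \eqref{goal}. \qed

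\section{Proof of Theorem \ref{t:msd}}\label{s:pf1}

Let $t\ge1$. By Lemma \ref{l:bare}\,(iii), the function $L\mapsto L^2/\lambda_L$ is continuous, is at most $1$ at $L=1$, and tends to infinity. Hence there is $L\ge\sqrt t$ with
\begin{equation}\label{Lt}
L^2=\lambda_L\,t .
\end{equation}
Put $K=L$, $\tau=\ln L$, $\nu=1/\epsilon$, $\lambda=\lambda(\nu,\tau)$ and $u=\lambda^2$. For $\sigma=\zeta/t$, the parameter $s$ in \eqref{id2} is exactly $\lambda\zeta$. We invert the Laplace transform and use $\frac1{2\pi i}\int_{\re\zeta=1}\dif\zeta\,e^\zeta\zeta^{-2}=1$:
\begin{equation}\label{brom}
\sqrt w=\frac{\E(\xi\cdot X_t)^2}{2\epsilon t}=\lambda+\frac1{2\pi i}\int_{\re\zeta=1}\dif\zeta\,\frac{e^\zeta}{\zeta^2}\big(D(\nu)|_{s=\lambda\zeta}-\lambda\big).
\end{equation}
The integral converges absolutely by Lemma \ref{l:bare}\,(ii). Suppose that $(\nu,\tau)$ is admissible and $\tau$ is large. Then the same lemma gives $|D(\nu)-\lambda|\lesssim\tau/\nu$ on the whole line. Hence the part $|\zeta|>\tau^{m+1}$ contributes $O(\tau^{-m}/\nu)$. On the remaining part we may apply Proposition \ref{p:main}.

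\smallskip

For (i), $\epsilon$ is fixed and $u$ is comparable to $\tau$. By \eqref{B1}, we may replace $B_{K,j}(\zeta)$ by $B_j(\zeta)$ at the cost of $K^{-1/4}\tau^C$. By \eqref{B2} we have $|B_j(\zeta)|\lesssim(1+\ln|\zeta|)^j$, so we may then extend the integrals to the whole line. This gives, for every $m$,
\begin{equation}\label{wexp}
\sqrt w=\lambda\Big(1+\sum_{j=1}^{m-1}\Gamma_ju^{-j}+O(u^{-m})\Big),\qquad
\Gamma_j:=\frac1{2\pi i}\int_{\re\zeta=1}\dif\zeta\,\frac{e^\zeta}{\zeta^2}B_j(\zeta).
\end{equation}
The numbers $\Gamma_j$ are real and depend only on $d$. Differentiating $\frac1{2\pi i}\int\dif\zeta\,e^\zeta\zeta^{-x}=1/\Gamma(x)$ at $x=2$ and using \eqref{coef}, we find $\Gamma_1=(\gamma-1)/4$. Hence $u$ has an asymptotic expansion $u=w+\frac12(1-\gamma)+\cdots$ in powers of $1/w$, with coefficients depending only on $d$. By \eqref{Lt} and $\lambda_L=\epsilon\sqrt u$,
\[
\ln(\epsilon t)=2\ln L-\tfrac12\ln u .
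\]
We insert \eqref{lam1} and then the expansion of $u$ in terms of $w$. Since $2\beta-\frac12=\frac{3-d}{2(d-1)}$, the result is \eqref{msd2}. Solving the case $m=1$ for $4w$ gives \eqref{msd1}.

\smallskip

For (ii) we have $\nu\ge1$. By Lemma \ref{l:boot}, $(\nu,\tau)$ is admissible once $\tau$ exceeds a constant that does not depend on $\epsilon$. For bounded $\tau$, the time $t\le L^2$ is bounded, and \eqref{msd3} follows from \eqref{GK}. For large $\tau$ we use \eqref{brom} with $m=1$. Since $\lambda\lesssim\tau\nu$ by \eqref{st1}, it yields $\sqrt w=\lambda+O(1/\lambda)$, and therefore
\[
\big(\E(\xi\cdot X_t)^2/2t\big)^2=\lambda_L^2+O(\epsilon^2).
\]
By \eqref{lam2} and $\lambda_L\ge1$, the quantity $\lambda_L^2$ is comparable to $1+\epsilon^2\ln L$. In view of $\ln L=\frac12\ln t+\frac14\ln\lambda_L^2$, it is also comparable to $1+\epsilon^2\ln t$. Inserting this expression for $\ln L$ into \eqref{lam2}, we obtain
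\[
\lambda_L^2=1+\tfrac{\epsilon^2}2\ln t+\big(\tfrac14-\beta\big)\epsilon^2\ln(1+\epsilon^2\ln t)+O(\epsilon^2).
\]
Since $\frac14-\beta=\frac{d-3}{4(d-1)}$, this is \eqref{msd3}. \qed

\appendix

\section{The first two orders of perturbation theory}\label{a:loops}

We verify \eqref{coef}. By Proposition \ref{p:ren} we may use the sharp cut-off, with $K=e^\tau$. The average of $|\Pi(k)\xi|^2$ over directions is $\frac{d-1}d$, so that $D_1=\frac12\int_\kappa^K\frac{r\,\dif r}{z+r^2}$, with $z=0$ for type I. Thus $B_{K,1}=D_1-D_1^\circ$ equals $h/2$ for type I. For type II it equals $\frac14\ln(1+K^2/z)-\frac\tau2$, which tends to $-\frac14\ln z$.

At second order there are two indecomposable diagrams, one nested and one crossed. By \eqref{wick},
\[
-D_2^\circ=\iint_{1\le|k|,|k'|\le K}\frac{\mu(\dif k)\mu(\dif k')}{|k+k'|^2}\Big(\frac{|\Pi(k)\xi|^2|\Pi(k')k|^2}{|k|^4}+\frac{(\xi\cdot\Pi(k)k')(\xi\cdot\Pi(k')k)}{|k|^2|k'|^2}\Big).
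\]
Let $\phi$ be the angle between $k$ and $k'$, and let $y=|k'|/|k|$. We average over $\xi$, use $\Pi(k)k'\cdot\Pi(k')k=-|k||k'|\cos\phi\sin^2\phi$, and integrate over $|k|$ at fixed $y$:
\[
-D_2^\circ(\tau)=\frac{d}{4(d-1)^2}\Big\langle\sin^2\phi\int_0^\infty\dif y\,(\tau-|\ln y|)_+\frac{(d-1)(y+\cos\phi)-d\cos\phi}{1+2y\cos\phi+y^2}\Big\rangle .
\]
Here $\langle\cdot\rangle$ is the average over $[0,\pi]$ with weight $\sin^{d-2}\phi$. We have
\[
\int_{e^{-\tau}}^{e^\tau}\frac{(y+\cos\phi)\,\dif y}{1+2y\cos\phi+y^2}=\tau,\qquad
\int_0^\infty\frac{\dif y}{1+2y\cos\phi+y^2}=\frac\phi{\sin\phi}.
\]
Moreover $\langle\sin^2\phi\rangle=\frac{d-1}d$, and an integration by parts gives $\langle\phi\sin\phi\cos\phi\rangle=-\frac{d-1}{d^2}$. Therefore
\[
-\frac{\dif D_2^\circ}{\dif\tau}=\frac\tau4+\frac1{4(d-1)}+o(1)=\frac\tau4+\frac\beta2+o(1)\qquad\text{as }\tau\to\infty .
\]
For type I, the coefficient of $g^2$ in \eqref{Bdef} gives
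\[
B_{K,2}=\frac{h\tau}4+D_2^\circ(\tau+h)-D_2^\circ(\tau)\longrightarrow-\frac{h^2}8-\frac{\beta h}2 .
\]

\section{Preliminaries on the environment process}\label{a:prelim}

We recall why \eqref{id1} and \eqref{id2} hold. The facts used here are standard, see \cite[Chapter 11]{KLO} and \cite{TV,CMOW}.

Since the drift is divergence-free, the environment $b(X_t+\cdot)$ is a stationary Markov process, and its time reversal is the same process with drift $-b$. The reversed motion on $[0,r]$ is driven by $W_{r-\cdot}-W_r$, which is thus independent of the environment at time $r$. Hence $W_t$ and $\int_0^t\dif r\,b(X_r)$ are uncorrelated, and
\begin{equation}\label{GK}
\tfrac12\E(\xi\cdot X_t)^2=t+\epsilon^2\int_0^t\dif r\,(t-r)\,\E\big[(\xi\cdot b(X_r))(\xi\cdot b(0))\big].
\end{equation}
We take the Laplace transform, divide the generator by $\epsilon$, and replace $b$ by $Kb(K\cdot)$. This gives \eqref{id2} with $D$ in the form \eqref{Dformal}. The stationary field $f=(s-\nu\Delta-b\cdot\nabla)^{-1}(\xi\cdot b)$ is square integrable together with its gradient. Thus $\rho f\in\cH$ solves $(T+S)\rho f=\varphi$ when tested against finite chaos expansions. Since $S$ is essentially skew-adjoint, $\rho f=(T+S)^{-1}\varphi$, so that \eqref{Dformal} agrees with \eqref{Ddef}.

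With the IR cut-off, the drift has a stationary square-integrable stream matrix. Then $\lambda_L=1+\E|\nabla\phi_L|^2$, where the corrector $\phi_L$ has a centered stationary square-integrable gradient and makes $\xi\cdot x+\phi_L$ harmonic for the generator \cite[Corollary 11.5]{KLO}. After rescaling, write $\nabla\phi_L=\nabla|P|^{-1}f$ with $f\in\cH$. The corrector equation says that $(\nu+S)f=\varphi$ in the same weak sense. Hence $f=(\nu+S)^{-1}\varphi$ and $\nu\|f\|^2=\langle\varphi,f\rangle$, which is \eqref{id1}.

\end{document}
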